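\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}

\title{Period maps of Topological Quantum Field Theories}
\author{Claude}
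\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $\SO_3$-quantum representations geometrize the moduli spaces of curves in every genus. For every odd level $\ell\ge7$, the universal cover of the twisted compactification $\Mb^\ell_{g,n}$ has an equivariant holomorphic spacelike immersion into the pseudo-hyperbolic space of the representation. The same holds at level $5$ once the elliptic tails are contracted, apart from two small cases. The five complex hyperbolic structures of Deroin and March\'e are immersions of codimension zero in this family.

The resulting K\"ahler metrics recover hyperbolic geometry. On every Riemann surface they give the hyperbolic area form with a relative $L^1$ error of exactly $3/\ell$, and after rescaling they converge to the Weil--Petersson form. We also prove that the representations are irreducible at every odd level, for every coloring, in every positive genus, the torus with trivial colors excepted. These results come from identifying the first Hodge bundle of the theory with the highest weight line of a Virasoro minimal model.
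\end{abstract}

\section{Introduction}

\subsection{Motivation}

Quantum representations of mapping class groups are defined by combinatorial rules in which no complex structure appears. Nevertheless, Deroin and March\'e \cite{DM} discovered that the Fibonacci representation uniformizes a compactification of $\M_{g,n}$ by the complex ball when $(g,n)$ is one of
\begin{equation}\label{five}
(0,4),\quad(0,5),\quad(1,2),\quad(1,3),\quad(2,1).
\end{equation}
Their guiding question was whether quantum representations provide geometric structures on moduli spaces in general. They considered the symmetric space of $\PU(p,q)$, and raised the problem of its other homogeneous spaces.

One cannot expect local isomorphisms in general, because the dimension of the representations grows exponentially with the genus. We show that \eqref{five} is nevertheless part of a structure which exists in every genus and at every odd level. It is the period map of the Hodge structures whose existence was proved by Godfard \cite{God}. That proof uses rigidity and non-abelian Hodge theory. It computes the Hodge numbers, and leaves the study of the period maps as a problem.

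Throughout, $\ell=2r+1\ge5$. We consider the $\SO_3$-theory of \cite{BHMV} at the root of unity $q=e^{\pm2i\pi/\ell}$, in the notation of \cite{DM}. The two signs give complex conjugate representations, and we choose between them in Section~\ref{ss:vir}. The colors are $0,2,\dots,\ell-3$. We call $\ell-3$ the \emph{fundamental color}, and we call the even member of $\{r-1,r\}$ the \emph{middle color}. For $\ell=5$ both are the non-trivial Fibonacci color.

Let $V_{g,n}$ be the Hermitian space attached to a surface of genus $g$ with $n$ points of middle color, where $2g-2+n>0$. The projective action of the pure mapping class group $\Mod_{g,n}$ on $V_{g,n}$ factors through the fundamental group of $\Mb^\ell_{g,n}$. This is the Deligne--Mumford compactification with an orbifold structure of order $\ell$ along the boundary \cite{EF,DM}.

\subsection{Geometrization in every genus}

For a Hermitian space $V$, put
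\[
\H(V)=\{[v]\in\P(V):\langle v,v\rangle>0\},\qquad
\omega=-\frac{i}{2\pi}\partial\bar\partial\log\langle v,v\rangle .
\]
This \emph{complex pseudo-hyperbolic space} is homogeneous under $\PU(V)$. It is the ball when $V$ has exactly one positive direction. A holomorphic map to $\H(V)$ is \emph{spacelike} if the pull-back of $\omega$ is a K\"ahler form. We write $\lambda$, $\psi=\sum\psi_i$ and $\delta$ for the Hodge, cotangent and boundary classes.

\begin{Main}\label{A}
Let $\ell\ge7$ be odd. For a suitable sign of the Hermitian form, there is an equivariant holomorphic spacelike immersion from the universal cover of $\Mb^\ell_{g,n}$ to $\H(V_{g,n})$. The K\"ahler form $\omega_\ell$ that it induces on $\Mb^\ell_{g,n}$ has class
\[
[\omega_\ell]=\frac{r(r-1)}{2\ell}\Big(\big(12-\tfrac2r\big)\lambda+\psi-\delta\Big).
\]
For $\ell=5$ and $(g,n)\ne(1,1),(2,0)$, the same holds on the orbifold $\Mb^\E_{g,n}$ of \cite{DM}, obtained by contracting the elliptic tails.
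\end{Main}

The precise result is a local Torelli theorem. The Hodge numbers begin with $1,\ 3g-3+n$, and the Higgs field identifies the tangent bundle with $\Hom(H^0,H^1)$ at every point, boundary included. So the periods behave like those of a complete family of Calabi--Yau manifolds. In particular these compact orbifolds are Kobayashi hyperbolic, by \cite{GS}. Here are some Hodge numbers at level $5$.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
$(g,n)$&$(0,5)$&$(1,3)$&$(2,1)$&$(0,6)$&$(2,2)$&$(3,0)$&$(4,0)$\\
\hline
ranks&$1,2$&$1,3$&$1,4$&$1,3,1$&$1,5,4$&$1,6,8$&$1,9,24,16$\\
\hline
\end{tabular}
\end{center}
In the cases \eqref{five} there are only two Hodge numbers. The immersion is then a local isometry from a complete manifold to the ball, and we recover the uniformizations of \cite{DM} without Siu's rigidity theorem. In every genus the class at level $5$ is $\frac15(11\lambda+\psi-\delta)$, whose slope $11$ is the threshold in the ampleness theorem of Cornalba and Harris \cite{CH}.

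\subsection{Hyperbolic geometry at large level}

Add one point of fundamental color to the $n$ points of middle color. The immersion still exists, and it gives a K\"ahler form $\omega'_\ell$ on the universal punctured curve $\pi:\M_{g,n+1}\to\M_{g,n}$. We normalize the Weil--Petersson form as usual, so that $[\omega_\WP]=2\pi^2\kappa_1$ \cite{Wol}.

\begin{Main}\label{B}
\begin{enumerate}
\item Let $C$ be any fiber of $\pi$, and let $dA$ be the area form of its complete hyperbolic metric. Then
\[
0<4\pi\,\omega'_\ell|_C\le dA,\qquad
\int_C4\pi\,\omega'_\ell=\Big(1-\frac3\ell\Big)\int_CdA .
\]
\item As $\ell\to\infty$, the forms $\frac{16\pi^2}{\ell}\omega'_\ell$ converge to $\pi^*\omega_\WP$ as currents on $\M_{g,n+1}$. If $n\ge1$, the forms $\frac{16\pi^2}{\ell}\omega_\ell$ converge to $\omega_\WP$ as currents on $\M_{g,n}$.
\end{enumerate}
\end{Main}

Thus the quantum representations carry the hyperbolic metrics of all Riemann surfaces at once, with an error which depends neither on the surface nor on its genus. In physics, a relation between the $(2,\ell)$ minimal string and Weil--Petersson volumes was proposed by Saad, Shenker and Stanford \cite{SSS}. Theorem~\ref{B} concerns the metrics themselves.

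\subsection{Irreducibility}

Roberts \cite{Rob} proved irreducibility for closed surfaces at prime level. His argument uses that distinct colors have distinct twist eigenvalues, which fails at composite level. Some composite levels were treated by Korinman \cite{Kor}. Koberda and Santharoubane \cite{KS} treated the $\SU_2$-theory at every level when a boundary component has color $1$. See also \cite{DGS} for recent work on density.

\begin{Main}\label{C}
Let $\ell\ge5$ be odd and let $q$ be any primitive $\ell$-th root of unity. Consider a surface with colored marked points, either of genus at least $2$, or of genus $1$ with at least one non-trivial color. Its $\SO_3$-quantum representation is irreducible on every finite index subgroup of $\Mod_{g,n}$.
\end{Main}

The exception is necessary, since the representation of the bare torus has finite image.

\subsection{The method}

The local systems that we study also arise from the $(2,\ell)$ minimal model of the Virasoro algebra \cite{BPZ,BFM}. That description provides a distinguished holomorphic section $\Omega$, with known boundary behavior and a differential equation, but with no positivity. The Hodge structure provides positivity, but no formula. Our main step is to prove that $\Omega$ lies in the first Hodge bundle (Section~\ref{s:first}). We move a point of fundamental color along a maximally degenerate curve, where the question reduces to bundles of rank two.

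Sections~\ref{s:hodge} and~\ref{s:vir} state the results we use about the two descriptions and work out the one-dimensional cases. Theorems~\ref{C}, \ref{A} and~\ref{B} are proved in Sections~\ref{s:first}, \ref{s:geom} and~\ref{s:limit}. We do not address the injectivity of the immersions, nor the kernel or the arithmeticity of the representations.

\section{Hodge structures on the $\SO_3$-modular functor}\label{s:hodge}

\subsection{Colors and flat bundles}

We label the colors by their \emph{depth} $x\in\{0,\dots,r-1\}$: the color of depth $x$ is the even member of $\{r-1-x,\,r+x\}$. The middle color has depth $0$, the fundamental color has depth
\[
f=r-2,
\]
and the trivial color has depth $r-1$. We write $a_+=\max(a,0)$.

A coloring $\bx=(x_1,\dots,x_n)$ defines a flat bundle $\V_g(\bx)$ on a finite abelian gerbe over $\Mb^\ell_{g,n}$, see \cite{God}. The gerbe only serves to extract roots of $\lambda$ and of the $\psi_i$, and we omit it from the notation. Degrees are rational numbers, computed in $H^2(\Mb_{g,n},\Q)$.

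Near the stratum of curves with dual graph $\Gamma$, the gluing axiom gives
\begin{equation}\label{glue}
\V_g(\bx)=\bigoplus_{\by}\V_\by .
\end{equation}
Here $\by$ runs over the colorings of the edges of $\Gamma$, the legs being colored by $\bx$, and $\V_\by$ is the tensor product of the spaces attached to the vertices. Along a boundary divisor, the depths $y$ with $\V_y\neq0$ are called its \emph{channels}. If $t_e$ is the plumbing parameter of an edge $e$, the corresponding orbifold coordinate is $s_e=t_e^{1/\ell}$.

\subsection{The Hodge numbers}

We index a polarized complex variation of Hodge structure $\bigoplus H^k$ so that the subbundles $F^k=\bigoplus_{j\le k}H^j$ are holomorphic and satisfy $\nabla F^k\subset F^{k+1}$. The Higgs field $\theta$ maps $H^k$ to $H^{k+1}$. The flat Hermitian form is definite on each $H^k$, with alternating signs. We refer to $k$ as the \emph{Hodge index}.

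\begin{Theorem}[Godfard \cite{God}]\label{godfard}
The bundles $\V_g(\bx)$ carry polarized complex variations of Hodge structure, with rational indices, compatible with gluing and with erasing a point of trivial color. They can be normalized so that the spheres with two points have index $0$. Then $\V_0(f,x,x+1)$ has index $0$, and $\V_0(f,0,0)$ has index $\epsilon/2$ for a sign $\epsilon$.
\end{Theorem}

The last sentence is the case $s=\ell-2$ of Godfard's formula for the Hodge numbers of the $\SU_2$-theory. In his notation, the graded fusion rule is $[1][k]=[k+1]+w_k[k-1]$, with $w_r=v$ and $w_k=u$ for $k\ne r$. Put $u=1$ and $v=w^2$, and divide $[k]$ by $w$ for $k\ge r$. Multiplication by $[1]$ becomes the adjacency matrix of a path whose middle edge has weight $w$, and multiplication by $[\ell-2]$ reverses the path. On the even colors this gives
\begin{equation}\label{mult}
e_f\,e_x=e_{x-1}+e_{x+1},\qquad e_{-1}:=w\,e_0,\quad e_r:=0 .
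\end{equation}
In graded dimensions, $w^j$ stands for a line of Hodge index $\epsilon j/2$. We determine $\epsilon$ in Lemma~\ref{ranktwo}.

\begin{Lemma}\label{numbers}
Let $\sigma=x+y+z$.
\begin{enumerate}
\item The space $\V_0(x,y,z)$ is non-zero exactly when $\sigma\le r-1$, or when $\sigma\equiv r-1\pmod2$ and $\sigma-2\min(x,y,z)\le r-1$. Its graded dimension is then $w^{(r-1-\sigma)_+}$.
\item The graded dimension of $\V_0(f,x,y,z)$ is $w^{r-\sigma}+w^{r-\sigma-2}$ if $\sigma\le r-2$. It is $w$ if $\sigma=r-1$, and it is an integer if $\sigma\ge r$. When the points $f$ and $x$ collide, the two terms of the first case correspond to the channels $(x-1)_+$ and $x+1$, in this order. In the second case the channel is $(x-1)_+$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $N(x,y,z)$ be the value announced in (1). Consider $N(x-1,y,z)+N(x+1,y,z)$, with the conventions of \eqref{mult}. For $\sigma\le r-1$ it is given by (2). For $\sigma\ge r$ it vanishes unless $\sigma\equiv r\pmod 2$. In that last case the Clebsch--Gordan rule identifies it with the dimension of the $\SU_2$-invariants in the tensor product of the representations of highest weights $1$, $r-1-x$, $r-1-y$, $r-1-z$.

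In all cases this sum is symmetric in $x,y,z$. Hence the matrices $N(x,\cdot,\cdot)$ satisfy the recursion \eqref{mult}. As $N(r-1,\cdot,\cdot)$ is the identity, they are the matrices of multiplication by the $e_x$.
\end{proof}

\section{The Virasoro model}\label{s:vir}

\subsection{The highest weight section}\label{ss:vir}

Put $T_x=x(x+1)/2$ and
\[
c=-\frac{2(r-1)(6r-1)}{\ell},\qquad h_x=\frac{T_x-T_{r-1}}{\ell}.
\]
In particular
\begin{equation}\label{weights}
h_1-h_0=\frac1\ell,\qquad -2h_f=1-\frac3\ell,\qquad \frac c2=12h_0-h_f .
\end{equation}
The simple Virasoro vertex algebra of central charge $c$ is the $(2,\ell)$ minimal model. Its simple modules are the irreducible modules of highest weights $h_0,\dots,h_{r-1}$. Their fusion rules are those of Lemma~\ref{numbers} at $w=1$ \cite{Wang}.

Attach these modules to the marked points. By Damiolini, Gibney and Tarasca \cite{DGT1,DGT2}, their coinvariants form a vector bundle $\mathbb V$ on $\Mb_{g,n}$ which satisfies factorization and sewing, and $\mathbb V\otimes\lambda^{-c/2}\otimes\bigotimes_i\psi_i^{-h_{x_i}}$ has a flat logarithmic connection. These local systems form a modular functor, whose category is a modular fusion category \cite{DW}.

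A ribbon fusion category with these fusion rules is an $\SO_3$-category at a primitive $\ell$-th root of unity \cite{FK}. The twists $e^{2i\pi h_x}$ show that this root is $e^{\pm2i\pi/\ell}$, the sign depending on orientation conventions. A modular functor is determined by its genus zero data \cite{AU}. So for one of the two signs, which we now fix, this modular functor is $\V$.

Let $\Omega=\Omega_\bx$ be the class in $\mathbb V$ of the tensor product of the highest weight vectors. When $n=0$ we use the vacuum vector at an auxiliary point. In local frames of $\lambda$ and of the $\psi_i$, we view $\Omega$ as a holomorphic section of $\V_g(\bx)$. We use three standard properties of this section.

\medskip\noindent
{\bf V1:} Generation. At every smooth pointed curve, $\Omega$ and its iterated covariant derivatives span the fiber of $\V_g(\bx)$.

\smallskip\noindent
{\bf V2:} Sewing. In a flat trivialization adapted to \eqref{glue}, the component of $\Omega$ in $\V_\by$ is
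\[
\prod_et_e^{h_{y_e}}\cdot\big(\Omega_\by+O(t)\big).
\]
Here $O(t)$ is holomorphic and vanishes when all the $t_e$ vanish. Up to a non-zero factor, $\Omega_\by$ is the tensor product of the highest weight sections of the vertices.

\smallskip\noindent
{\bf V3:} The equation of Belavin, Polyakov and Zamolodchikov. Suppose that the last point has depth $f$, and let $z$ be a local coordinate on the fibers of the map $\pi$ which forgets it. Use the frame $dz$ at that point, and frames pulled back by $\pi$ for the other factors. Then
\begin{equation}\label{bpz}
\partial_z^2\Omega=\frac2\ell\,Y\Omega+a\,\Omega .
\end{equation}
Here $a$ is a holomorphic function and $Y$ is a holomorphic vector field which does not depend on $\ell$. Its projection $\xi_z=\pi_*Y$ is the Schiffer variation at $z$: up to a universal constant, it is the evaluation of quadratic differentials at $z$.

\medskip
Indeed, the connection is defined by the action of the Virasoro algebra at the marked points \cite[Chapter 17]{FBZ}, \cite{DGT1}. Property V1 says that each module is generated by its highest weight vector. Property V3 says that $L_{-1}^2-\frac2\ell L_{-2}$ kills the vector of weight $h_f$. Property V2 is the leading term of the sewing formula \cite{DGT2}. Note that by V1, $\Omega$ spans $\V_0(x,y,z)$.

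For a boundary divisor $D$, let $y_D$ be its least channel. By V2 and Hartogs' theorem, $\Omega$ extends over $\Mb^\ell_{g,n}$ to a holomorphic map
\begin{equation}\label{L}
\Omega:L\longrightarrow\V_g(\bx),\qquad
L=-\frac c2\lambda-\sum_ih_{x_i}\psi_i+\sum_Dh_{y_D}\delta_D .
\end{equation}
In a local frame of $L$, the factor $t^{h_y}$ of V2 becomes $s^{T_y-T_{y_D}}$.

\subsection{One-dimensional moduli spaces}

The next lemma is a count of the zeros of a Wronskian. The method is classical for characters of minimal models \cite{Mil}, and closely related degree computations appear in \cite{Choi}.

\begin{Lemma}\label{wronski}
Let $\V$ be one of
\[
\V_0(0,0,0,0),\quad \V_0(1,0,0,0),\quad \V_0(1,1,0,0),\quad \V_1(0),\quad \V_1(1),
\]
or $\V_0(f,x,y,z)$ with $x+y+z\le r-1$. Let $N$ be its rank. At every smooth curve, $\Omega$ and its first $N-1$ derivatives form a basis of $\V$. The map \eqref{L} vanishes nowhere.
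\end{Lemma}

\begin{proof}
At a boundary point each channel contributes a line, spanned by $\Omega_y$, and the exponents $h_y$ are distinct. So \eqref{L} does not vanish there, and the Wronskian with respect to $t\partial_t$ has order exactly $\sum_yh_y$ in $t$. Since $\deg\det\V=0$, the weighted number of its zeros in the interior is
\[
Z=\binom N2\deg(K+\delta)+N\deg\Big(\frac c2\lambda+\sum_i h_{x_i}\psi_i\Big)-\sum_D\deg\delta_D\sum_yh_y ,
\]
where $K$ is the canonical class of $\Mb_{g,n}$. We check that $Z=0$, using Lemma~\ref{numbers} and the identity $\sum_{y<N}T_y=(N-1)N(N+1)/6$.

On $\Mb_{0,4}$, the classes $K+\delta$, $\psi_i$ and $\delta_D$ have degree $1$. Thus
\[
\ell Z=\ell\binom N2+N\Big(\sum_iT_{x_i}-T_{r-1}\Big)-\sum_D\sum_yT_y .
\]
For $(0,0,0,0)$ and $(1,0,0,0)$ the channels are $0,\dots,N-1$, with $N=r$ and $N=r-1$ respectively. In both cases $\ell Z=\binom N2(\ell-r-(r+1))=0$. Passing from $(1,0,0,0)$ to $(1,1,0,0)$ replaces the channel $r-2$ by $r-1$ at one boundary point. The second term and the last sum both increase by $r-1$, so $Z$ is unchanged.

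For $(f,x,y,z)$ with $\sigma\le r-2$, we have $h_{(x-1)_+}+h_{x+1}=2h_x+1/\ell$. Hence $Z=1+2h_f-3/\ell=0$. If $\sigma=r-1$, then $Z=h_f+\sigma/\ell=0$.

On $\Mb_{1,1}$, the classes $K+\delta$, $\lambda$, $\psi$, $\delta$ have degrees $\frac1{12},\frac1{24},\frac1{24},\frac12$. For $x\in\{0,1\}$ the channels of $\V_1(x)$ are $0,\dots,N-1$, and \eqref{weights} gives
\[
24\,\ell Z=N\Big(T_x-\tfrac12(2N-r)(2N-r-1)\Big).
\]
If $x=0$, then $2N-r$ is $0$ or $1$. If $x=1$, it is $2$ for $r$ even and $-1$ for $r$ odd. So $Z=0$ again.
\end{proof}

\begin{Lemma}\label{ranktwo}
If $\sigma=x+y+z\le r-2$, the first Hodge bundle of $\V_0(f,x,y,z)$ is $\Omega(L)$. It has degree $(r-1-\sigma)/\ell$, and the second Hodge bundle has the opposite degree. If $\sigma\ge r-1$, the bundle $\V_0(f,x,y,z)$ is unitary. Moreover $\epsilon=-1$.
\end{Lemma}

\begin{proof}
If $\sigma\ge r-1$ there is a single Hodge index, by Lemma~\ref{numbers}. If $\sigma\le r-2$ there are two Hodge lines, and \eqref{L} gives $\deg L=-h_f-\sigma/\ell=(r-1-\sigma)/\ell>0$. The last Hodge bundle of a variation over a compact curve has non-positive degree. So $\Omega$ maps $L$ into the first one, isomorphically by Lemma~\ref{wronski}.

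At a boundary point, $\Omega$ lies in the least channel. This channel carries the higher power of $w$ and the lower Hodge index, so $\epsilon=-1$.
\end{proof}

\section{The first Hodge bundle}\label{s:first}

\subsection{Shallow colorings}

Let $\Gamma$ be a trivalent graph of genus $g$ whose legs are colored by $\bx$. For a vertex $a$, let $\beta_a$ be the sum of the depths of the legs at $a$. Given a coloring $\by$ of the edges, let $\sigma_a\ge\beta_a$ be the sum of all three depths at $a$. By Lemmas~\ref{numbers} and~\ref{ranktwo}, a non-zero $\V_\by$ is a line of Hodge index
\begin{equation}\label{index}
\frac12\sum_a\min(\sigma_a,r-1)+\text{constant}.
\end{equation}
These indices are congruent modulo $1$, because $\min(\sigma_a,r-1)\equiv\sigma_a\pmod2$. From now on we shift them, for each bundle, so that the least one is $0$.

\begin{Definition}
The coloring $\bx$ is \emph{shallow} if $\Gamma$ can be chosen with $\beta_a\le r-2$ at every vertex.
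\end{Definition}

For a shallow coloring, \eqref{index} is minimal only at $\by=0$, so \emph{$H^0$ is a line bundle}. In positive genus we can choose $\Gamma$ with at most one leg at each vertex, so every coloring by non-trivial colors is shallow. The colorings $(0,\dots,0)$ and $(0,\dots,0,f)$ are shallow in every genus.

\begin{Theorem}\label{top}
If $\bx$ is shallow, then $\Omega_\bx$ takes its values in $H^0$.
\end{Theorem}

\subsection{Moving a point of fundamental color}

\begin{Proposition}\label{moving}
Let $\bx$ be shallow and $\W=\V_g(\bx,f)$. Then $H^0(\W)$ is a line bundle, and it contains the highest weight section of $\W$.
\end{Proposition}

\begin{proof}
Choose $\Gamma$ as in the definition. Let $C_0$ be the fiber of $\pi:\Mb^\ell_{g,n+1}\to\Mb^\ell_{g,n}$ over the corresponding point. Its normalization has one component $C_a\simeq\Mb^\ell_{0,4}$ for each vertex $a$. By the gluing axiom,
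\[
\W|_{C_a}=\bigoplus_\by\V_0(f,\by_a)\otimes\bigotimes_{b\ne a}\V_0(\by_b)
\]
as variations of Hodge structure, where $\by_b$ is the triple of depths at $b$. The factors with $b\neq a$ are constant and have dimension at most $1$.

Up to a constant, the least Hodge index of the summand $\by$ is
\[
-\frac12(r-\sigma_a)_+-\frac12\sum_{b\ne a}(r-1-\sigma_b)_+ .
\]
It is minimal only for $\by=0$. So $H^0$ is a line bundle, whose restriction to $C_a$ is the first Hodge line of the summand $\by=0$. By V2 and Lemma~\ref{ranktwo}, $\Omega$ identifies $L|_{C_a}$ with this line. In particular
\[
\deg L|_{C_a}=\frac{r-1-\beta_a}{\ell}>0 .
\]

\emph{We claim that $\Hom(L,H^k)$ has no non-zero holomorphic section over $C_0$ when $k\ge1$.} Let $\eta$ be a section. By Lemma~\ref{ranktwo}, a Hodge bundle of $\V_0(f,\by_a)$ is either unitary flat, or a line of degree $\pm(r-1-\sigma_a)/\ell$. It can receive a non-zero map from $L|_{C_a}$ only if it is the first Hodge line and $\sigma_a=\beta_a$. The last condition means that $\by$ vanishes on the edges at $a$. Such a map is a section of a line bundle of degree zero, so it vanishes nowhere.

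Suppose that $\eta$ has a non-zero component of color $\by$ on $C_a$, and let $e$ be an edge from $a$ to $b$. The node of $C_0$ given by $e$ corresponds to the trivalent graph obtained by attaching the leg $f$ at the middle of $e$. At this point, our component is a non-zero vector of the line colored by $0$ on both halves of $e$ and by $\by$ elsewhere. Distinct colorings $\by$ give distinct lines of the decomposition \eqref{glue}. Therefore $\eta$ also has a non-zero component of color $\by$ on $C_b$, and $\by$ vanishes on the edges at $b$. As $\Gamma$ is connected, $\by=0$. Then $k=0$, which proves the claim.

Now let $k$ be the least integer such that $\Omega(L)\subset F^k$. Then $\Omega$ induces a non-zero holomorphic section of $\Hom(L,H^k)$ on $\Mb^\ell_{g,n+1}$. In an orbifold chart of $\Mb^\ell_{g,n}$, choose a disc centered at $\pi(C_0)$ over which this section is not identically zero. The fiber $C_0$ is reduced, since $\pi$ has the equation $s=s's''$ at the nodes. Dividing by the largest possible power of the coordinate of the disc gives a non-zero section over $C_0$. By the claim, $k=0$.
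\end{proof}

\begin{proof}[Proof of Theorem~\ref{top}]
Let $\bx'$ be a shallow coloring with at least one point, and put $x=x'_1\le r-2$. We apply Proposition~\ref{moving} to $\W=\V_g(\bx',f)$, near the divisor $D$ on which the last point meets the first. Along $D$,
\[
\W=\V_g(\bx^-)\oplus\V_g(\bx^+),
\]
where $\bx^-$ and $\bx^+$ are obtained from $\bx'$ by replacing $x$ with $(x-1)_+$ and $x+1$. By V2,
\[
\Omega=\Omega_{\bx^-}+s^{2x+1}\,\Omega_{\bx^+}+O(s^\ell).
\]
Setting $s=0$ shows that $\Omega_{\bx^-}$ lies in the line $H^0(\W)$. This line is therefore the first Hodge bundle of the summand $\V_g(\bx^-)$.

By transversality, $s^{-2x}\partial_s\Omega$ lies in $F^1$. As $2x+1<\ell$, it tends to $(2x+1)\Omega_{\bx^+}$ when $s\to0$. So $\Omega_{\bx^+}\in F^1$. The summand $\V_g(\bx^+)$ has no part of index $0$ in $\W$. Hence $\Omega_{\bx^+}$ lies in the first Hodge bundle of this summand.

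If $n\ge1$ and $x_1=0$, then $\bx=\bx^-$ for $\bx'=\bx$. If $x_1\ge1$, then $\bx=\bx^+$ for the shallow coloring $\bx'=(x_1-1,x_2,\dots,x_n)$. If $n=0$, take $\bx'=(f)$. Then $\bx^+$ is a single point of trivial color, which we erase.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}

By Galois conjugation it is enough to treat our root of unity. We erase the points of trivial color, so that the coloring is shallow. A finite index subgroup may be enlarged to contain the kernel of the projective representation. It then defines a finite cover of $\Mb^\ell_{g,n}$.

On this compact K\"ahler orbifold the variation is semisimple, and the Hodge components of a flat endomorphism are flat \cite{Del}. So it is enough to show that a flat endomorphism $A$ which shifts the Hodge index by a fixed integer $j$ is a scalar.

By V1 and Theorem~\ref{top}, a flat endomorphism which kills $H^0$ is zero. If $j<0$, this applies to $A$. If $j>0$, it applies to the adjoint of $A$. If $j=0$, then $A$ acts on the line $H^0$ by one of its eigenvalues $\mu$, and it applies to $A-\mu$.\qed

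\medskip
The proof works for every shallow coloring, including those of genus $0$. For such colorings the polarization is therefore a real multiple of the Hermitian form of the TQFT. We choose its sign so that it is positive on $H^0$.

\section{Geometrization of the moduli spaces}\label{s:geom}

In this section $\bx$ is either $(0,\dots,0)$, or $(0,\dots,0,f)$ with $(g,n)\ne(1,1)$. When $\ell=5$ these colorings coincide, and we assume $(g,n)\ne(1,1),(2,0)$. Put $d=3g-3+n$. Let $X=\Mb^\ell_{g,n}$ if $\ell\ge7$, and $X=\Mb^\E_{g,n}$ if $\ell=5$.

\begin{Theorem}\label{torelli}
The map $\Omega:L\to H^0$ is an isomorphism. The line $H^0$ defines an equivariant holomorphic map from the universal cover of $X$ to the projective space of the representation. Its differential $TX\to\Hom(H^0,H^1)$ is an isomorphism at every point.
\end{Theorem}

This implies Theorem~\ref{A} and the existence of $\omega'_\ell$. Indeed, the Hermitian form is positive on $H^0$ and negative on $H^1$, so the map is spacelike. The induced form is the Chern form of $L$. Since $y_D=0$ for every $D$, formula \eqref{L} gives $L=-\frac c2\lambda-h_0(\psi-\delta)$ when $\bx=(0,\dots,0)$, which is the announced class.

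\subsection{Reduction to the one-dimensional strata}

\begin{Lemma}\label{rank}
The bundle $H^1$ has rank $d$.
\end{Lemma}

\begin{proof}
For $(g,n)=(1,1)$ the channel $y$ has Hodge index $y$, and the channel $1$ exists because $r\ge3$.

Otherwise choose a trivalent graph without loops. By \eqref{index}, the Hodge index of $\by$ is half the sum of the integers $\min(\sigma_a,r-1)-\beta_a$. Such an integer is positive as soon as an edge at $a$ has positive depth. So if the index is $1$, the edges of positive depth all join the same two vertices, and the integer equals $1$ at both.

If $r\ge3$, one of these two vertices has $\beta_a=0$, hence $\sigma_a=1$. If $r=2$, then $\sigma_a\in\{1,3\}$, and $\sigma_a=3$ would force $(g,n)=(2,0)$. Thus $\by$ has depth $1$ on a single edge and depth $0$ elsewhere. Conversely, each of the $d$ edges gives a line of index $1$.
\end{proof}

The closed one-dimensional strata span $H_2(\Mb_{g,n},\Q)$, see \cite{GKM}. An effective divisor which meets none of them is thus numerically trivial, hence zero by projectivity. We apply this first to the zeros of $\Omega:L\to H^0$. We then apply it to the degeneracy locus of the differential, which is the zero locus of a determinant by Lemma~\ref{rank}. So we only have to work on these strata.

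\subsection{The levels $\ell\ge7$}

Consider a point of a closed one-dimensional stratum. All the vertices of its graph are trivalent spheres, except possibly one. That vertex is a sphere with four points or a torus with one point, and we call its modulus $\tau$. By V2,
\begin{equation}\label{expansion}
\Omega=\Omega_0+\sum_es_e\,\Omega_e+O(|s|^2).
\end{equation}
Here $\Omega_0$ corresponds to $\by=0$, and $\Omega_e$ to the coloring with depth $1$ on $e$ and $0$ elsewhere. These vectors lie in distinct summands of \eqref{glue}.

At the trivalent vertices, the triples which occur are $(0,0,0)$, $(1,0,0)$, $(1,1,0)$, $(f,0,0)$ and $(f,1,0)$. They all have sum at most $r-1$, because $r\ge3$. The spaces which occur at the remaining vertex are all covered by Lemma~\ref{wronski}. Hence $\Omega_0$ and all the $\Omega_e$ are non-zero. For $\by=0$ the remaining vertex has rank $r$, $2$ or $\lfloor(r+1)/2\rfloor$, which is at least $2$. By the same lemma, $\Omega_0$ and $\partial_\tau\Omega_0$ are independent.

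So $\Omega$ and its $d$ partial derivatives are linearly independent at our point. This proves Theorem~\ref{torelli} for $\ell\ge7$.

\subsection{The Fibonacci level}

For $r=2$ the argument above still shows that $\Omega$ vanishes nowhere. The computation of the differential fails in two places: a loop at a trivalent vertex gives the forbidden triple $(1,1,0)$, and $\V_1(0)$ has rank one. Both occur only on the divisor $E\subset\Mb^5_{g,n}$ of curves with an elliptic tail.

Along $E$, the line $H^0$ is the tensor product of the flat line $\V_1(0)$ with a line which does not depend on the tail. So the period map is constant on the fibers of the contraction $\Mb^5_{g,n}\to X$. By \cite[Sections 2.3 and 2.4]{DM}, this contraction is an isomorphism on fundamental groups and its Jacobian has divisor $E$. The period map therefore descends to a holomorphic map on the universal cover of $X$. Its degeneracy divisor on $\Mb^5_{g,n}$ is $E+Z$ with $Z$ effective, and we must show that $Z$ meets no one-dimensional stratum.

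Take a point of such a stratum. For its $j$-th elliptic tail, let $s_j$ be the coordinate of the attaching node and let $\tau_j$ be an orbifold coordinate on $\Mb^5_{1,1}$. We choose the frame of $L$ so that the highest weight section of each factor $\V_1(0)$ is constant.

The bundle $\V_1(1)$ has rank two. Its highest weight section $\chi$ and the derivative $\chi'$ are independent everywhere. At smooth tails this is Lemma~\ref{wronski}. At the nodal tail it follows from V2, the channels being $0$ and $1$.

By V2 again, $s_j^{-1}\partial_{\tau_j}\Omega$ is holomorphic, and at our point
\[
\partial_{s_j}\Omega=\chi(\tau_j)\otimes\Omega_j,\qquad
s_j^{-1}\partial_{\tau_j}\Omega=\chi'(\tau_j)\otimes\Omega_j .
\]
Here $\Omega_j$ is the highest weight section of the rest of the curve, with depth $1$ at the attaching point and $0$ on all its edges. The tail is attached to a rational component because $(g,n)\ne(2,0)$, so $\Omega_j\ne0$ as before. The directions which do not involve the tails are treated as in \eqref{expansion}, and they land in other summands.

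The Jacobian determinant is thus $\prod_js_j$ times a unit. Hence $Z$ does not contain our point, and Theorem~\ref{torelli} is proved.\qed

\section{The limit of large level}\label{s:limit}

We now take $\W=\V_g(0,\dots,0,f)$ on $\M_{g,n+1}$. Let $D_i$ be the divisor where the last point meets the $i$-th one. Over the smooth curves we have $\psi_i=\pi^*\psi_i+D_i$ and $\psi_{n+1}=K_\pi+\sum D_i$, where $K_\pi$ is the relative canonical class. So \eqref{L} reads
\begin{equation}\label{LW}
L=-h_f\Big(K_\pi+\sum_iD_i\Big)+\pi^*\Big(-\frac c2\lambda-h_0\psi\Big).
\end{equation}
In the frame of V3, put $\Phi=-\log\langle\Omega,\Omega\rangle$. Then $\omega'_\ell=\frac i{2\pi}\partial\bar\partial\Phi$.

\subsection{The hyperbolic metric}

Fix a fiber $C$. Let $\theta$ be the Higgs field in the direction $\partial_z$, let $|\cdot|$ be the Hodge norm, and put
\[
\gamma=\Phi_{z\bar z}=|\theta\Omega|^2/|\Omega|^2 .
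\]
This function is positive by Theorem~\ref{torelli}. Since $\Omega\in H^0$, the right-hand side of \eqref{bpz} lies in $F^1$. Hence
\[
\theta^2\Omega=0 .
\]
For a non-vanishing holomorphic section $\eta$ of a Hodge bundle, Griffiths' curvature formula gives
\[
(\log|\eta|^2)_{z\bar z}\ge\frac{|\theta^*\eta|^2-|\theta\eta|^2}{|\eta|^2}.
\]
Take $\eta=\theta\Omega$. Then $\theta\eta=0$, $\theta^*\eta=\gamma\Omega$ and $|\eta|^2=\gamma e^{-\Phi}$. We obtain
\begin{equation}\label{ahlfors}
(\log\gamma)_{z\bar z}\ge2\gamma .
\end{equation}

Write the complete hyperbolic metric of $C$ as $4\rho|dz|^2$, so that $(\log\rho)_{z\bar z}=2\rho$. By the Ahlfors--Schwarz lemma, \eqref{ahlfors} implies $\gamma\le\rho$. This is the inequality $4\pi\omega'_\ell|_C\le dA$. By \eqref{LW} and \eqref{weights},
\[
\int_C4\pi\,\omega'_\ell=-4\pi h_f\,(2g-2+n)=\Big(1-\frac3\ell\Big)\int_CdA .
\]
This proves the first part of Theorem~\ref{B}.

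\subsection{The Weil--Petersson form}

We pass to the limit in \eqref{bpz}. This is the classical heuristic which relates that equation to accessory parameters, and the estimate just obtained makes it rigorous here.

Work over a small open set of $\M_{g,n}$. The function $u=\Phi+h_f\log\rho$ does not depend on the coordinate $z$. At a puncture, $\Phi$ is bounded in the frame $dz/z$, so $u$ has only a $\log\log$ singularity. On each compactified fiber we thus have, as currents,
\[
\frac i{2\pi}\partial\bar\partial u=\omega'_\ell-\Big(1-\frac3\ell\Big)\frac{dA}{4\pi}.
\]
By the first part of the theorem, this measure has total variation $O(1/\ell)$, and its absolute value is at most $dA/4\pi$. Let $u_0$ be the function on the base obtained by averaging $u$ against a fixed smooth, compactly supported probability density on the fibers. The gradient of the Green function is locally integrable. So Green's formula gives
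\begin{equation}\label{conv}
u-u_0\to0,\qquad u_z\to0,
\end{equation}
locally uniformly on $\M_{g,n+1}$.

Take the Hermitian product of \eqref{bpz} with $\Omega$, and divide by $\langle\Omega,\Omega\rangle$. We find
\[
\Phi_z^2-\Phi_{zz}=-\frac2\ell\,Y\Phi+a .
\]
By \eqref{conv}, the left-hand side converges in the sense of distributions to
\[
Q=\tfrac14(\log\rho)_z^2-\tfrac12(\log\rho)_{zz},
\]
the Fuchsian projective connection of the fibers. Also $\Phi-u_0$ is locally bounded, so $\frac1\ell Y(\Phi-u_0)\to0$ in the sense of distributions. The operator $\bar\partial$ of the total space kills $a$, and we get
\begin{equation}\label{limit}
-\frac2\ell\,\bar\partial(\xi_zu_0)\longrightarrow\bar\partial Q .
\end{equation}

We now use the theorem of Zograf and Takhtajan \cite{ZT}, see also \cite{McM}. The difference between the Fuchsian projective structures and a holomorphic family of projective structures is a $(1,0)$-form on Teichm\"uller space, and its $\bar\partial$ is a universal multiple of $\omega_\WP$. In other words, $\bar\partial Q$ is a universal multiple of $\omega_\WP(\xi_z,\cdot)$.

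The fields $\xi_z$ are holomorphic. They span the tangent space of the base when $z$ ranges over any open set. Integrating \eqref{limit} against finitely many test functions of $z$ therefore shows that $\frac1\ell\cdot\frac i{2\pi}\partial\bar\partial u_0$ converges to $b\,\omega_\WP$, for a constant $b$ independent of $(g,n)$. Since $\Phi-u_0$ is locally bounded,
\[
\frac1\ell\,\omega'_\ell\longrightarrow b\,\pi^*\omega_\WP .
\]
To find $b$, take $g\ge3$ and pass to $H^2(\M_{g,n+1},\R)$. By \eqref{LW}, the classes of the left-hand side tend to $\frac18\pi^*(12\lambda+\psi)=\frac18\pi^*\kappa_1$, which is not zero. Hence $b=1/16\pi^2$.

Finally suppose $n\ge1$. By V2, the restriction of $\Omega$ to $D_1$ is the highest weight section of $\V_g(0,\dots,0)$. Choose $z$ ranging over the unit disc and centered at the first marked point, and let $\widetilde\Phi$ be the potential in the frame $dz/z$. Then $\widetilde\Phi|_{z=0}$ is a potential for $\omega_\ell$.

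Inequality \eqref{ahlfors} holds in the orbifold coordinate $s=z^{1/\ell}$. By the Ahlfors--Schwarz lemma on the disc $|s|<1$, both $\widetilde\Phi$ and $-\log(1-|s|^2)-\widetilde\Phi$ are subharmonic. So $\widetilde\Phi|_{z=0}$ differs from the mean of $\widetilde\Phi$ on the circle $|z|=\frac12$ by at most $-\log(1-4^{-1/\ell})=O(\log\ell)$. By \eqref{conv},
\[
\widetilde\Phi|_{z=0}=u_0+O(\log\ell),
\]
locally uniformly on the base. Hence $\frac1\ell\omega_\ell\to b\,\omega_\WP$, which completes the proof of Theorem~\ref{B}.\qed

\end{document}
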